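\documentclass[11pt]{amsart}

\usepackage{fullpage,cite,enumitem}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{setspace}
\usepackage[bookmarks]{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ct}{\operatorname{ct}}

\begin{document}

\title{The minimum size of high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a triangulation of the $d$-dimensional torus needs at least $2^{d/2}$ vertices, and that $O(1.9996^d)$ vertices suffice. This disproves Lutz's conjecture that the minimum is $2^{d+1}-1$. For complexes with the homotopy type, or the cohomology ring, of the torus, we show that the minimum is $2^{d/2+o(d)}$, which disproves a conjecture of Lee, Lim, and Nevo.
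\end{abstract}

\maketitle
\setstretch{1.1}

\section{Introduction and main results}

For a compact polyhedron $X$, let $\Delta(X)$ be the least number of vertices of a simplicial complex homeomorphic to $X$.
The least number of vertices of a complex that is only homotopy equivalent to $X$ is the \emph{covering type} $\ct(X)$; see~\cite{KW,GMP}.
Lutz's survey~\cite{Lutz} describes many manifolds for which these questions have been studied.
For real projective space, a construction with $2^{d+1}-1$ vertices was beaten by a subexponential one in~\cite{AAK}, and both quantities are now known to be $\exp(\Theta(\sqrt d))$~\cite{FHMNV}.

Much less is known for the torus $T^d=\R^d/\Z^d$.
K\"uhnel and Lassmann~\cite{KL84,KL88} triangulated it with $2^{d+1}-1$ vertices, and Lutz conjectured that no triangulation is smaller~\cite[Conjecture~21]{Lutz}.
This is classical for $d\le2$.
Following work of Lim~\cite{Lim}, the case $d=3$ was recently proved by Lee, Lim, and Nevo~\cite{LLN}.
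In general dimension, the lower bound $\binom{d+2}2$ of Arnoux and Marin~\cite{AM} was improved by Frick, Hosseini, Myzelev, Narnapatti, and Vasileuski~\cite{FHMNV}, so that the best previous estimates were
\begin{equation}\label{eq:known}
\exp(\Omega(\sqrt d))\le\ct(T^d)\le\Delta(T^d)\le2^{d+1}-1.
\end{equation}
We improve both ends of \eqref{eq:known}. The growth is exponential, but Lutz's conjecture fails in every sufficiently large dimension:

\begin{theoremA}\label{thm:A}
There is a constant $C$ such that, for all $d\ge1$,
\[
2^{d/2}\le\Delta(T^d)\le C\cdot1.9996^d.
\]
Moreover, $\Delta(T^d)<2^d$ for all $d\ge5\cdot10^6$.
\end{theoremA}

As a route to Lutz's conjecture, Lee, Lim, and Nevo proposed that every simplicial complex with the cohomology ring of $T^d$ has at least $2^{d+1}-1$ vertices~\cite[Conjecture~4.1]{LLN}.
For this problem we find the exact exponential rate.

\begin{theoremA}\label{thm:B}
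A finite simplicial complex $K$ with $d$ classes in $H^1(K;\Q)$ whose cup product is nonzero has at least $2^{d/2}$ vertices.
For all large $d$, some simplicial complex homotopy equivalent to $T^d$ has at most
\[
4d^8e^{\sqrt{3d\ln d}}\cdot2^{d/2}
\]
vertices.
In particular, $\ct(T^d)$ and the least number of vertices of a complex with the cohomology ring of $T^d$ both equal $2^{d/2+o(d)}$.
\end{theoremA}

We do not determine the exponential rate of $\Delta(T^d)$ itself, and our bounds do not improve the known ones in small dimensions.
Theorem~\ref{thm:B} shows that a lower bound with a base larger than $\sqrt2$ would have to use more than the homotopy type.

\textbf{Proof sketch.}
For the lower bound, pass to the $\Z^d$-cover of $K$ and view its points as probability distributions $p$ on vertices.
The cup product forces every equivariant continuous map from this cover to $\R^d$ to be onto.
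With a fixed point theorem we turn this into a measure on pairs $(p,y)$, where $y\in\R^d$, and a family of gradients of convex functions $G_u$, one for each vertex $u$.
If $u$ and $v$ are sampled independently from $p$, then $G_u(y)$ and $G_v(y)$ are almost Gaussian and almost uncorrelated.
A change of variables then shows that some vertex has at least $2^{d/2}-1$ neighbors.
This last step is adapted from the transport proofs of the sharp Young inequality by Barthe~\cite{Barthe} and of the entropy power inequality by Rioul~\cite{Rioul}.

For the upper bound in Theorem~\ref{thm:A}, we color the vertices of the Freudenthal triangulation of $\R^k$ with five colors, so that a monochromatic edge changes either few or almost all coordinates.
The familiar division of a cube into five tetrahedra uses no long diagonal.
We use it to triangulate a product of three colored complexes in a way that saves one color.
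After four rounds we have a triangulation of $(\R^k)^{81}$ in which every edge is monochromatic in some factor.
An error-correcting code then gives a lattice of small index with simplicial quotient.

For the upper bound in Theorem~\ref{thm:B}, we use that two random points of a high-dimensional unit ball are at distance about $\sqrt2$, rather than $2$.
We take a \v Cech complex of random points on a suitable flat torus and discard the rare edges that are not shortest geodesics.
The result is still homotopy equivalent to the torus.

\subsection*{Organization of the paper}
Section~2 contains the transport inequality, the fixed point argument, the lemma on colored products, and the choice of the flat torus.
Section~3 deduces one lower bound and two upper bounds from them, which together prove Theorems~\ref{thm:A} and~\ref{thm:B}.
Section~4 discusses the remaining gap.

\subsection*{Use of AI}
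This paper was written by an AI model. No proof in it depends on a computer search.

\section{Transport, diagonals, and lattices}

We write $|K|$ for the geometric realization of a simplicial complex $K$, and $N[u]$ for the set consisting of a vertex $u$ and its neighbors.
The Euclidean norm is $\|\cdot\|$, and $\#S$ is the cardinality of $S$.
Both constructions use the following standard criterion.

\begin{lemma}\label{lem:quotient}
Let $\Lambda\cong\Z^d$ act simplicially on a complex $X$, freely on its vertices.
If each set $N[u]$ meets each orbit at most once, then $X/\Lambda$ is a simplicial complex whose vertices are the vertex orbits, and $|X|\to|X/\Lambda|$ is a covering.
\end{lemma}

\begin{proof}
The vertices of a simplex lie in distinct orbits, so the action on $|X|$ is free and each simplex embeds in the quotient.
Two simplices that meet the same vertex orbits can be translated so as to share a vertex $u$.
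Their vertex sets then lie in $N[u]$, so they coincide.
\end{proof}

\subsection{A Gaussian transport inequality}

We bound the overlap of two densities in terms of the monotone maps that carry them to a Gaussian.

Let $g(y)=(2\pi)^{-d/2}e^{-\|y\|^2/2}$.
For $M>0$, put $Z_M=\int_{\|y\|\le M}g$, and let $\gamma_M$ be the probability measure with density $g/Z_M$ on the ball $\|y\|\le M$.
We need three facts, in which $D^2$ is the Alexandrov Hessian, defined almost everywhere for a convex function.
\begin{enumerate}[label=(T\arabic*)]
\item For every probability density $f$ on $\R^d$, there is a convex function $\phi$ whose gradient pushes $f\,dy$ forward to $\gamma_M$. This gradient is unique $f\,dy$-almost everywhere~\cite{Brenier,McCann95}.
\item For such a $\phi$, we have $f=Z_M^{-1}g(\nabla\phi)\det D^2\phi$ almost everywhere with respect to $f\,dy$; see~\cite[Section~4]{McCann97} or~\cite[Theorem~4.8]{Villani}.
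\item Every convex $\psi:\R^d\to\R$ satisfies $\int g(\nabla\psi)\det D^2\psi\,dy\le\int g=1$; see~\cite[Section~4]{McCann97}.
\end{enumerate}
In (T1) we may take $\phi$ to be finite and $M$-Lipschitz, by replacing it with the supremum of its affine minorants whose slopes have norm at most $M$.

\begin{lemma}\label{lem:transport}
Let $f_1,f_2$ be probability densities on $\R^d$.
Suppose that $G_i=\nabla\phi_i$ pushes $f_i\,dy$ forward to $\gamma_M$, where $\phi_i:\R^d\to\R$ is convex, for $i=1,2$. Then
\[
\int\sqrt{f_1f_2}\;e^{-\langle G_1,G_2\rangle/2}\,dy\le Z_M^{-1}\,2^{-d/2}.
\]
\end{lemma}

\begin{proof}
Put $\psi=(\phi_1+\phi_2)/\sqrt2$.
Expanding $\|G_1+G_2\|^2$ gives
\[
g(\nabla\psi)=\sqrt{g(G_1)g(G_2)}\;e^{-\langle G_1,G_2\rangle/2}.
\]
The determinant is log-concave on positive semidefinite matrices, so almost everywhere
\[
\det D^2\psi=2^{d/2}\det\frac{D^2\phi_1+D^2\phi_2}2\ge2^{d/2}\sqrt{\det D^2\phi_1\,\det D^2\phi_2}.
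\]
Multiply these two relations and apply (T2) on the set where $f_1f_2>0$.
This shows that the integrand in the lemma is at most $Z_M^{-1}2^{-d/2}g(\nabla\psi)\det D^2\psi$ almost everywhere.
Now apply (T3).
\end{proof}

\subsection{Balancing the transport maps}\label{sec:balance}

We attach a transport map to each vertex of a complex, in such a way that the maps nearly average to zero.

Let $K$ be a finite simplicial complex, and let $F:|K|\to T^d$ be a map such that every map homotopic to $F$ is surjective.
Let $\widetilde K$ be the $\Z^d$-cover of $K$ pulled back by $F$.
Write $V$ for its vertex set and $u+\lambda$ for the action, and fix a set $V_0\subset V$ of orbit representatives.
Any two equivariant continuous maps $|\widetilde K|\to\R^d$ are joined by an equivariant straight-line homotopy.
Hence every such map descends to a surjection $|K|\to T^d$.

A point $p\in|\widetilde K|$ is a probability vector $(p_u)_{u\in V}$ supported on a simplex.
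Put $x_{u+\lambda}=\lambda$ for $u\in V_0$ and $\lambda\in\Z^d$, and put $x(p)=\sum_up_ux_u$.
Let $D$ be the maximum of $\|x_u-x_v\|$ over all $u\in V$ and $v\in N[u]$.
Given $M,\varepsilon>0$, define
\[
\Omega=\{(p,y)\in|\widetilde K|\times\R^d:\ \|y-x(p)\|\le M/\varepsilon\}.
\]
The diagonal action of $\Z^d$ on $\Omega$ has compact quotient.

Let $\mathcal M$ be the set of invariant Borel measures on $\Omega$ whose $y$-marginal is Lebesgue measure.
Equivalently, $\mathcal M$ is the set of probability measures on $\Omega/\Z^d$ that project to Haar measure on $T^d$.
It is convex and weakly compact.
For $\mu\in\mathcal M$, the $y$-marginal of $p_u\mu$ has a density $\rho_u$ with $0\le\rho_u\le1$, supported in the ball $\|y-x_u\|\le D+M/\varepsilon$.
Its mass $\pi_u=\int\rho_u$ depends only on the orbit of $u$, and $\sum_{u\in V_0}\pi_u=1$.

\begin{proposition}\label{prop:balance}
There are $\mu\in\mathcal M$ and convex $M$-Lipschitz functions $\phi_u:\R^d\to\R$, for $u\in V$, with $\phi_{u+\lambda}(y+\lambda)=\phi_u(y)$, such that
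\begin{enumerate}[label=(\roman*),font=\upshape]
\item $\nabla\phi_u$ pushes $\rho_u\,dy$ forward to $\pi_u\gamma_M$ for every $u\in V$;
\item $\sum_up_u\nabla\phi_u(y)=\varepsilon(x(p)-y)$ for $\mu$-almost every $(p,y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi$ be the set of equivariant families $\phi=(\phi_u)$ of convex $M$-Lipschitz functions with $\phi_u(x_u)=0$.
It is convex, and by the Arzel\`a--Ascoli theorem it is compact for locally uniform convergence.
Both $\Phi$ and $\mathcal M$ are metrizable.

For $\phi\in\Phi$ and $p\in|\widetilde K|$, let $Y_\phi(p)$ be the unique minimizer of the strongly convex function
\begin{equation}\label{eq:penalty}
y\longmapsto\sum_up_u\phi_u(y)+\frac\varepsilon2\|y-x(p)\|^2.
\end{equation}
The point $Y_\phi(p)$ is continuous in $(\phi,p)$ and equivariant in $p$, and $\|Y_\phi(p)-x(p)\|\le M/\varepsilon$.
Let $\mathcal M(\phi)$ be the convex set of all $\mu\in\mathcal M$ with
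\[
\int_{\Omega/\Z^d}\|y-Y_\phi(p)\|\,d\mu=0.
\]
The integral is continuous in $(\phi,\mu)$, so $\phi\mapsto\mathcal M(\phi)$ has closed graph.
Also, $Y_\phi$ descends to a continuous surjection $|K|\to T^d$.
Lifting Haar measure along a Borel section of this surjection gives an element of $\mathcal M(\phi)$.

For $\mu\in\mathcal M$, let $\Phi(\mu)$ be the set of all $\phi\in\Phi$ that satisfy (i).
It is nonempty by the existence part of (T1), applied to each $u\in V_0$ with $\pi_u>0$.
It is convex by the uniqueness part.
To check that $\mu\mapsto\Phi(\mu)$ has closed graph, let $\mu^j\to\mu$ and $\phi^j\to\phi$ with $\phi^j\in\Phi(\mu^j)$, and fix $u$.
The densities $\rho^j_u$ are bounded by $1$, are supported in a fixed ball $B_u$, and converge to $\rho_u$ against continuous functions.
Thus they converge to $\rho_u$ against every function in $L^1(B_u)$.
By convexity, $\nabla\phi^j_u\to\nabla\phi_u$ almost everywhere.
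For continuous $f$, it follows that $f(\nabla\phi^j_u)\to f(\nabla\phi_u)$ in $L^1(B_u)$, and so
\[
\int f(\nabla\phi_u)\rho_u\,dy=\lim_j\int f(\nabla\phi^j_u)\rho^j_u\,dy=\lim_j\pi^j_u\int f\,d\gamma_M=\pi_u\int f\,d\gamma_M.
\]
Hence $\phi\in\Phi(\mu)$.

The Kakutani--Fan--Glicksberg theorem~\cite{Glicksberg} states that a set-valued self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point, provided it has closed graph and nonempty convex values.
Applied to $(\phi,\mu)\mapsto\Phi(\mu)\times\mathcal M(\phi)$, it gives a pair with $\phi\in\Phi(\mu)$ and $\mu\in\mathcal M(\phi)$.
The first inclusion is (i).
Since the $y$-marginal of $\mu$ is Lebesgue measure, all $\phi_u$ are differentiable at $y$ for $\mu$-almost every $(p,y)$.
Then (ii) is the first-order condition for the minimum of \eqref{eq:penalty}.
\end{proof}

\subsection{Removing diagonals from products}

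We triangulate a triple product without new vertices so that the number of colors drops by one.

Here a \emph{triangulation of $\R^e$} is a locally finite triangulation by straight simplices with vertex set $\Z^e$.
Colorings of the vertices are not required to be proper.

\begin{lemma}\label{lem:colors}
Let $X$ be a triangulation of $\R^e$ and let $c:\Z^e\to\{0,\dots,q-1\}$, where $q\ge2$.
Suppose that both are invariant under a lattice $\Gamma\subseteq\Z^e$.
Then there are a triangulation $X'$ of $(\R^e)^3$ refining $X\times X\times X$ and a coloring $c':(\Z^e)^3\to\{0,\dots,q-2\}$, both invariant under $\Gamma^3$, with the following property.
If $u=(u_1,u_2,u_3)$ and $v=(v_1,v_2,v_3)$ are adjacent in $X'$ and $c'(u)=c'(v)$, then $c(u_a)=c(v_a)$ for some $a$.
\end{lemma}

\begin{proof}
Put $\omega(0)=0$ and $\omega(j)=2j-1$ for $j\ge1$.
For a vertex $w=(w_1,w_2,w_3)$, write $\omega_a=\omega(c(w_a))$ and define
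\[
h(w)=-(\omega_1\omega_2+\omega_1\omega_3+\omega_2\omega_3)+
\begin{cases}2&\text{if }\omega_1=\omega_2=\omega_3=1,\\0&\text{otherwise.}\end{cases}
\]
Subdivide each cell of $X\times X\times X$ by the lower convex hull of the heights $h$.
These subdivisions agree on common faces.
Let $X'$ be the pulling triangulation of the resulting polytopal complex for the lexicographic order on $\Z^{3e}$; see~\cite{DRS} for both operations.
It has the same vertices as the product, and it is $\Gamma^3$-invariant because $h$ and the order are.

Let $uv$ be an edge of $X'$ with $c(u_a)\ne c(v_a)$ for all $a$.
The eight points of $\prod_a\{u_a,v_a\}$ are the vertices of a box in the product complex, and $uv$ is a long diagonal of this box.
As $u$ and $v$ lie on a common face of the lower hull, some affine function is at most $h$ at these eight points and equals $h$ at $u$ and $v$.
Therefore
\begin{equation}\label{eq:hull}
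\frac{h(u)+h(v)}2\le\frac1{\#S}\sum_{w\in S}h(w)
\end{equation}
for every set $S$ of vertices of the box whose barycenter is the center of the box.

First, the pairs $\{c(u_a),c(v_a)\}$ are not all equal to $\{0,1\}$.
Otherwise the colors identify the vertices of the box with $\{0,1\}^3$, and $h$ equals $0$ at the points with at most one $1$ and equals $-1$ at the others.
The left side of \eqref{eq:hull} would be $-1/2$, while $S=\{000,011,101,110\}$ makes the right side $-3/4$.
So the gaps $\delta_a=|\omega(c(u_a))-\omega(c(v_a))|$ are all at least $1$, and one of them is at least $2$.

Next, let $w^-$ and $w^+$ be the vertices of the box with the smaller and the larger color, respectively, in all three factors.
We claim that $\{u,v\}=\{w^-,w^+\}$.
If not, then along $uv$ the color moves in one direction in one factor, say the first, and in the opposite direction in the other two.
At most one of $w^\pm$ has colors $(1,1,1)$, so
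\[
h(u)+h(v)-h(w^-)-h(w^+)\ge\delta_1(\delta_2+\delta_3)-2\ge1.
\]
This contradicts \eqref{eq:hull} for $S=\{w^-,w^+\}$.
We may thus assume that $c(u_a)<c(v_a)$ for all $a$.

Finally, define
\[
c'(w)=\begin{cases}j-1&\text{if }c(w_1)=c(w_2)=c(w_3)=j\ge1,\\ \min_ac(w_a)&\text{otherwise.}\end{cases}
\]
Its values lie in $\{0,\dots,q-2\}$.
For our edge, put $m=\min_ac(u_a)$. Then
\[
c'(u)\le m\le\min_ac(v_a)-1\le c'(v).
\]
If equality held throughout, then $v$ would have colors $(m+1,m+1,m+1)$, so $u$ would have colors $(m,m,m)$, and $c'(u)=m$ would force $m=0$.
We have excluded this case, so $c'(u)\ne c'(v)$.
\end{proof}

\subsection{A flat torus with few ambiguous differences}

We find a lattice and a large polytope such that most differences of points of the polytope lie in the Voronoi cell.
The choice of lattice follows the averaging argument of lattice coding theory; compare Poltyrev~\cite{Poltyrev}.

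For a lattice $\Lambda\subset\R^d$, let
\[
Q=\{w\in\R^d:\ \|w\|<\|w-\lambda\|\text{ for all }\lambda\in\Lambda\setminus\{0\}\}.
\]
This set is convex and symmetric, and no two of its points are congruent modulo $\Lambda$.

\begin{lemma}\label{lem:lattice}
For all large $d$, there are a lattice $\Lambda\subset\R^d$ and a $d$-polytope $A=-A$ such that
\begin{enumerate}[label=(\roman*),font=\upshape]
\item for every $z\in A$, a uniformly random $\xi\in A$ satisfies $\Pr[\xi-z\notin Q]\le d^{-5}$;
\item $A$ injects into $\R^d/\Lambda$;
\item $\vol(\R^d/\Lambda)/\vol A\le3d^6e^{\sqrt{3d\ln d}}\,2^{d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ and $z$ be independent uniform points of the unit ball $B$.
Put $s=\sqrt{12(\ln d)/d}$ and $R=\sqrt{2+2s}$.
If $\|\xi-z\|>R$, then $\langle\xi,z\rangle<-s$.
For fixed $z$, this confines $\xi$ to a cap that fits in a ball of radius $\sqrt{1-s^2}$.
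Hence
\[
\Pr[\|\xi-z\|>R]\le(1-s^2)^{d/2}\le d^{-6}.
\]

The Minkowski--Hlawka theorem~\cite{Hlawka} states that for $d\ge2$, a continuous compactly supported $f\ge0$, and $W,\varepsilon>0$, some lattice of covolume $W$ has $\sum_{\lambda\ne0}f(\lambda)<W^{-1}\int f+\varepsilon$.
Apply it with
\[
f(\lambda)=\Pr[\|\xi-z-\lambda\|\le R],\qquad W=d^6R^d\vol B,\qquad\varepsilon=d^{-6}.
\]
Since $\int f=R^d\vol B$, we get a lattice $\Lambda$ with $\sum_{\lambda\ne0}f(\lambda)\le2d^{-6}$.
A point outside $Q$ of norm at most $R$ is within distance $R$ of a nonzero lattice point.
Therefore $\Pr[\xi-z\notin Q]\le3d^{-6}$.

The function $z\mapsto\vol(B\cap(z+Q))$ is even, and it is log-concave by the Brunn--Minkowski inequality.
So the set
\[
A_0=\{z\in B:\ \vol(B\cap(z+Q))\ge(1-6d^{-6})\vol B\}
\]
is symmetric and convex.
Markov's inequality gives $\vol A_0\ge\frac12\vol B$.
Choose a symmetric polytope $A\subseteq A_0$ with $\vol A\ge\frac13\vol B$.
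The probability in (i) is then at most $18d^{-6}\le d^{-5}$.
For $z,z'\in A$, part (i) provides a point $\xi$ with $\xi-z\in Q$ and $\xi-z'\in Q$, which proves (ii).
Part (iii) follows from $R^d\le2^{d/2}e^{sd/2}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

\subsection{The lower bound}

We prove the bound for the number of neighbors of a single vertex.

\begin{theorem}\label{thm:lower}
Let $K$ be a finite simplicial complex with classes $\alpha_1,\dots,\alpha_d\in H^1(K;\Q)$ such that $\alpha_1\smile\dots\smile\alpha_d\ne0$.
Then some vertex $u$ of $K$ has $\#N[u]\ge2^{d/2}$.
\end{theorem}

\begin{proof}
After scaling, the $\alpha_i$ are integral, so they are the pullbacks of the standard generators of $H^1(T^d;\Q)$ under a map $F:|K|\to T^d$.
A punctured torus has no cohomology in degree $d$, so every map homotopic to $F$ is surjective.
We use the notation of Section~\ref{sec:balance}.
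Fix $M,\varepsilon>0$, take $\mu$ and $(\phi_u)$ from Proposition~\ref{prop:balance}, and write $G_u=\nabla\phi_u(y)$.

Choose $(u,v,p,y)\in V_0\times V\times\Omega$ at random according to the probability measure $p_up_v\,d\mu(p,y)$.
For a $\Z^d$-invariant function $J$ on $V\times V\times\Omega$, unfolding the quotient gives
\begin{equation}\label{eq:unfold}
\E J=\int_{\Omega/\Z^d}\sum_{u,v\in V}p_up_v\,J(u,v,p,y)\,d\mu.
\end{equation}

First we bound the correlation of $G_u$ and $G_v$.
Given $u$, the point $y$ has density $\rho_u/\pi_u$, so $G_u$ has law $\gamma_M$ and mean zero.
If $y'$ is a conditionally independent copy of $y$, then monotonicity of $\nabla\phi_u$ yields
\[
2\,\E\langle G_u,y\rangle=\E\langle\nabla\phi_u(y)-\nabla\phi_u(y'),y-y'\rangle\ge0.
\]
Moreover, $\|G_u\|\le M$, and $\|x(p)\|\le D$ because $x_u=0$ and $p_u>0$.
By \eqref{eq:unfold} and Proposition~\ref{prop:balance}(ii),
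\begin{equation}\label{eq:corr}
\E\langle G_u,G_v\rangle=\varepsilon\,\E\langle G_u,x(p)-y\rangle\le\varepsilon MD.
\end{equation}

Next we apply the transport inequality.
The $y$-marginal of $p_up_v\mu$ vanishes unless $v\in N[u]$, and its density is at most $\min(\rho_u,\rho_v)\le\sqrt{\rho_u\rho_v}$.
Hence Lemma~\ref{lem:transport} gives
\[
\begin{aligned}
\E\,e^{-\langle G_u,G_v\rangle/2}
&\le\sum_{u\in V_0}\sum_{v\in N[u]}\int\sqrt{\rho_u\rho_v}\;e^{-\langle G_u,G_v\rangle/2}\,dy\\
&\le Z_M^{-1}2^{-d/2}\sum_{u\in V_0}\sum_{v\in N[u]}\sqrt{\pi_u\pi_v}.
\end{aligned}
\]
The covering maps each set $N[u]$ bijectively onto the corresponding set in $K$, so the last double sum may be computed in $K$.
Since $\sqrt{\pi_u\pi_v}\le(\pi_u+\pi_v)/2$, it is at most $\sum_{u\in V_0}\pi_u\,\#N[u]\le\max_u\#N[u]$.
Together with Jensen's inequality and \eqref{eq:corr}, this proves
\[
\max_u\#N[u]\ge Z_M\,e^{-\varepsilon MD/2}\,2^{d/2}.
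\]
The number $D$ does not depend on $M$ or $\varepsilon$.
Let $\varepsilon\to0$, and then let $M\to\infty$.
\end{proof}

\subsection{Small triangulations}

We iterate Lemma~\ref{lem:colors} and divide by a lattice built from a binary code.

\begin{theorem}\label{thm:upper}
For every $k\ge1$, we have $\Delta(T^{81k})\le(3k)^{81}\,2^{81k-0.029k}$.
\end{theorem}

\begin{proof}
Let $X_0$ be the Freudenthal triangulation of $\R^k$.
Its simplices are the chains in the coordinatewise order on $\Z^k$ that lie in a unit cube.
If $v\in N[u]$, then $v-u=\pm\mathbf1_S$ for some $S\subseteq\{1,\dots,k\}$, where $\mathbf1_S$ is the indicator vector.
Write $s(v)$ for the sum of the coordinates of $v$, and color $v$ by
\[
c(v)=\lfloor5s(v)/k\rfloor\bmod5.
\]
This coloring is invariant under $\Gamma=\{w\in\Z^k:s(w)\equiv0\bmod k\}$.
If $v-u=\pm\mathbf1_S$ and $c(u)=c(v)$, then the two integer parts differ by $0$ or $5$, so
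\begin{equation}\label{eq:short}
\#S<k/5\qquad\text{or}\qquad\#S>4k/5.
\end{equation}

Four applications of Lemma~\ref{lem:colors} reduce the number of colors from five to one.
They produce a $\Gamma^{81}$-invariant triangulation $X$ of $(\R^k)^{81}$ that refines the product of $81$ copies of $X_0$.
Every edge of $X$ is monochromatic in the last coloring.
Going back through the four rounds, we see that whenever $v\in N[u]$ in $X$, there is an index $a\in\{1,\dots,81\}$ with $c(u_a)=c(v_a)$.

As in the Gilbert--Varshamov bound, let $\mathcal C\subseteq\mathbb F_2^k$ be a maximal linear subspace whose nonzero vectors all have weight at least $2k/5$.
By maximality, every coset of $\mathcal C$ contains a vector of weight less than $2k/5$.
So the index of $\mathcal C$ is at most
\[
\sum_{i<2k/5}\binom ki\le2^{H(2/5)k}\le2^{0.971k},
\]
where $H$ is the binary entropy function and $H(2/5)=0.97095\ldots$.
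Let $\Lambda$ be the lattice of all $(w_1,\dots,w_{81})\in(\Z^k)^{81}$ such that
\begin{enumerate}[label=(\alph*)]
\item $s(w_a)\equiv0\pmod{3k}$ for all $a$;
\item $w_1,\dots,w_{81}$ all reduce modulo $2$ to the same element of $\mathcal C$.
\end{enumerate}
Then $\Lambda\subseteq\Gamma^{81}$, and the index of $\Lambda$ in $\Z^{81k}$ is at most $(3k)^{81}\,2^{80k}\,2^{0.971k}$.

It remains to check the hypothesis of Lemma~\ref{lem:quotient}.
Suppose that $v,v'\in N[u]$ and $v-v'\in\Lambda$.
For each $a$, the integers $s(v_a-u_a)$ and $s(v'_a-u_a)$ lie in $[-k,k]$, so they are equal by (a).
We can therefore write
\[
v_a-u_a=\pm\mathbf1_{S_a},\qquad v'_a-u_a=\pm\mathbf1_{S'_a},
\]
with the same sign and with $\#S_a=\#S'_a$.
By (b), the symmetric differences $S_a\triangle S'_a$ are all equal to the support of one vector of $\mathcal C$.
For an index $a$ with $c(u_a)=c(v_a)$, \eqref{eq:short} gives $\#(S_a\triangle S'_a)<2k/5$.
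That vector of $\mathcal C$ is therefore zero, and $v=v'$.
Thus $X/\Lambda$ is a simplicial triangulation of $\R^{81k}/\Lambda\cong T^{81k}$ with $[\Z^{81k}:\Lambda]$ vertices.
\end{proof}

\subsection{Small complexes homotopy equivalent to the torus}

We choose the vertices at random in the flat torus of Lemma~\ref{lem:lattice}.

\begin{theorem}\label{thm:homotopy}
For all large $d$, we have $\ct(T^d)\le4d^8e^{\sqrt{3d\ln d}}\,2^{d/2}$.
\end{theorem}

\begin{proof}
Take $\Lambda$, $Q$, and $A$ from Lemma~\ref{lem:lattice}, and put $L=\vol(\R^d/\Lambda)/\vol A\ge1$.
Choose $n=\lceil d^2L\rceil$ independent uniform points of $\R^d/\Lambda$, and let $V\subset\R^d$ be their preimage.
By Lemma~\ref{lem:lattice}(iii), $n$ is at most the bound in the theorem.
Put
\[
\eta=\frac1{4d},\qquad A'=(1-\eta)A,\qquad A''=(1-2\eta)A,\qquad V_x=V\cap(x+A').
\]
Note that $\vol A''\ge\frac12\vol A$.
We claim that, with positive probability,
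\begin{equation}\label{eq:apex}
\text{for every $x\in\R^d$ there is $v\in V_x$ such that $v-w\in Q$ for all $w\in V_x$.}
\end{equation}

The centers of a maximal family of disjoint translates of $\frac\eta2A$ in $\R^d/\Lambda$ form a set of at most $(8d)^dL$ points.
Every $x\in\R^d$ lies in $x_0+\eta A$ for some lift $x_0$ of one of these points, and then
\[
x_0+A''\subseteq x+A'\subseteq x_0+A.
\]
Fix $x_0$, and form the graph on $V\cap(x_0+A)$ in which $v$ and $w$ are joined when $v-w\notin Q$.
To prove the claim, it suffices to show that this graph has an isolated vertex in $x_0+A''$, except with probability $e^{-\Omega(d^2)}$.
Indeed, $(8d)^dL=e^{O(d\ln d)}$, so a union bound then applies.

By Lemma~\ref{lem:lattice}(ii), the numbers of points of $V$ in $x_0+A$ and in $x_0+A''$ are binomial.
Their means are at most $d^2+1$ and at least $d^2/2$, respectively.
By Chernoff's bound, they are at most $2d^2$ and at least $d^2/4$, except with probability $e^{-\Omega(d^2)}$.
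If there are at least $d^2/4$ points in $x_0+A''$ and none of them is isolated, then the graph contains a forest with $j=\lceil d^2/8\rceil$ edges.
Condition on which of the $n$ points fall in the image of $x_0+A$, and suppose there are at most $2d^2$ of them.
Their lifts are independent and uniform in $x_0+A$.
Exposing the vertices of a given forest outward from its roots, Lemma~\ref{lem:lattice}(i) shows that the forest is present with probability at most $d^{-5j}$.
There are at most $(2d^4)^j$ forests, so one of them is present with probability at most $(2/d)^j$.
This proves the claim.

Fix $V$ satisfying \eqref{eq:apex}.
Let $X$ be the complex of all finite $\sigma\subset V$ such that all differences of points of $\sigma$ lie in $Q$ and the convex polytope
\[
U_\sigma=\{x\in\R^d:\ \sigma\subseteq V_x\}=\bigcap_{v\in\sigma}(v+A')
\]
is nonempty.
It is locally finite and $\Lambda$-invariant.
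Since $N[u]\subset u+Q$, Lemma~\ref{lem:quotient} shows that $X/\Lambda$ is a simplicial complex with at most $n$ vertices, covered by $X$.

Consider the locally finite polyhedron
\[
P=\bigcup_{\varnothing\ne\sigma\in X}U_\sigma\times|\sigma|\subseteq\R^d\times|X|.
\]
Its two projections are proper and surjective.
The fiber over $x\in\R^d$ is the subcomplex of $X$ induced on $V_x$, which is a cone by \eqref{eq:apex}.
The fiber over a point in the relative interior of $|\sigma|$ is $U_\sigma$.
By Smale's Vietoris theorem~\cite{Smale}, a proper surjection of locally finite polyhedra whose fibers are contractible polyhedra is a weak homotopy equivalence.
Hence $|X|\simeq P\simeq\R^d$ is contractible.
So $X/\Lambda$ is aspherical with fundamental group $\Z^d$, and it is homotopy equivalent to $T^d$.
\end{proof}

Theorems~\ref{thm:lower} and~\ref{thm:homotopy} prove Theorem~\ref{thm:B}, and Theorem~\ref{thm:lower} also gives the lower bound in Theorem~\ref{thm:A}.
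For the upper bound, recall that a product of simplicial complexes can be triangulated without new vertices, so
\begin{equation}\label{eq:product}
\Delta(T^{a+b})\le\Delta(T^a)\,\Delta(T^b).
\end{equation}
For $d\ge81$, write $d=81k+r$ with $0\le r\le80$.
Theorem~\ref{thm:upper} and the bound $\Delta(T^r)\le2^{r+1}-1$ give
\[
\Delta(T^d)\le2^{d+1}(3k)^{81}\,2^{-0.029k}.
\]
This is $O(1.9996^d)$, because $2^{1-0.029/81}<1.99951$.
The function $81\log_2(3k)-0.029k$ is less than $-57$ at $k=50000$ and is decreasing from there on.
Thus $\Delta(T^d)<2^d$ for $d\ge81\cdot50000$, which completes the proof of Theorem~\ref{thm:A}.

\section{Approach to the exact growth rate}

By \eqref{eq:product} and Fekete's lemma, $\lim_{d\to\infty}\Delta(T^d)^{1/d}$ exists.
Theorem~\ref{thm:A} places it in the interval $[\sqrt2,1.9996]$.
We expect the lower end to be correct, but we have not been able to turn the complexes of Theorem~\ref{thm:homotopy} into manifolds.

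\begin{conjecture}
The minimal number of vertices in a triangulation of $T^d$ is $2^{d/2+o(d)}$.
\end{conjecture}

Much is lost in Lemma~\ref{lem:colors}, which triples the dimension to save a single color.
A natural first step is to ask whether $[0,1]^t$ has a triangulation without new vertices in which adjacent vertices differ in at most $(\frac12+o(1))t$ coordinates.
The constant $\frac12$ cannot be lowered.
Indeed, the center of the cube lies in some simplex, and two vertices sampled independently from its barycentric coordinates differ in $t/2$ coordinates on average.
Such Hamming distances in regular triangulations were studied, for a different purpose, in~\cite{JKS}.
It would also be interesting to know the first dimension in which the K\"uhnel--Lassmann triangulation is not minimal; by~\cite{LLN}, it is at least four.

\begin{thebibliography}{FHMNV26}

\bibitem[AAK22]{AAK}
K.~Adiprasito, S.~Avvakumov, and R.~Karasev, \emph{A subexponential size triangulation of $\mathbb RP^n$}, Combinatorica \textbf{42} (2022), 1--8.

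\bibitem[AM91]{AM}
P.~Arnoux and A.~Marin, \emph{The K\"uhnel triangulation of the complex projective plane from the view point of complex crystallography, Part II}, Mem. Fac. Sci. Kyushu Univ. Ser. A \textbf{45} (1991), 167--244.

\bibitem[Bar98]{Barthe}
F.~Barthe, \emph{Optimal Young's inequality and its converse: a simple proof}, Geom. Funct. Anal. \textbf{8} (1998), 234--242.

\bibitem[Bre91]{Brenier}
Y.~Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem[DRS10]{DRS}
J.~A. De~Loera, J.~Rambau, and F.~Santos, \emph{Triangulations: Structures for Algorithms and Applications}, Springer, 2010.

\bibitem[FHMNV26]{FHMNV}
F.~Frick, K.~Hosseini, E.~Myzelev, A.~Narnapatti, and A.~Vasileuski, \emph{A topological Figiel--Lindenstrauss--Milman theorem and its applications}, arXiv:2609.10402.

\bibitem[Gli52]{Glicksberg}
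I.~L. Glicksberg, \emph{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc. \textbf{3} (1952), 170--174.

\bibitem[GMP20]{GMP}
D.~Govc, W.~Marzantowicz, and P.~Pave\v si\'c, \emph{Estimates of covering type and the number of vertices of minimal triangulations}, Discrete Comput. Geom. \textbf{63} (2020), 31--48.

\bibitem[Hla43]{Hlawka}
E.~Hlawka, \emph{Zur Geometrie der Zahlen}, Math. Z. \textbf{49} (1943), 285--312.

\bibitem[JKS23]{JKS}
M.~Joswig, M.~Klimm, and S.~Spitz, \emph{The polyhedral geometry of truthful auctions}, Integer Programming and Combinatorial Optimization (IPCO 2023), Springer, 2023.

\bibitem[KW16]{KW}
M.~Karoubi and C.~Weibel, \emph{On the covering type of a space}, Enseign. Math. \textbf{62} (2016), 457--474.

\bibitem[KL84]{KL84}
W.~K\"uhnel and G.~Lassmann, \emph{The rhombidodecahedral tessellation of $3$-space and a particular $15$-vertex triangulation of the $3$-dimensional torus}, Manuscripta Math. \textbf{49} (1984), 61--77.

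\bibitem[KL88]{KL88}
W.~K\"uhnel and G.~Lassmann, \emph{Combinatorial $d$-tori with a large symmetry group}, Discrete Comput. Geom. \textbf{3} (1988), 169--176.

\bibitem[LLN26]{LLN}
S.~Lee, G.~Lim, and E.~Nevo, \emph{The minimum size of the 3-dimensional torus}, arXiv:2611.15358.

\bibitem[Lim26]{Lim}
G.~Lim, \emph{No 13-vertex triangulation of the three-torus}, arXiv:2611.14367.

\bibitem[Lut05]{Lutz}
F.~H. Lutz, \emph{Triangulated manifolds with few vertices: Combinatorial manifolds}, arXiv:math/0506372.

\bibitem[McC95]{McCann95}
R.~J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. \textbf{80} (1995), 309--323.

\bibitem[McC97]{McCann97}
R.~J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.

\bibitem[Pol94]{Poltyrev}
G.~Poltyrev, \emph{On coding without restrictions for the AWGN channel}, IEEE Trans. Inform. Theory \textbf{40} (1994), 409--417.

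\bibitem[Rio16]{Rioul}
O.~Rioul, \emph{Yet another proof of the entropy power inequality}, arXiv:1606.05969.

\bibitem[Sma57]{Smale}
S.~Smale, \emph{A Vietoris mapping theorem for homotopy}, Proc. Amer. Math. Soc. \textbf{8} (1957), 604--610.

\bibitem[Vil03]{Villani}
C.~Villani, \emph{Topics in Optimal Transportation}, American Mathematical Society, 2003.

\end{thebibliography}

\end{document}
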